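\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Bb}{\mathbb B}
\newcommand{\X}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{{\rm i}}
\newcommand{\pa}{\partial}
\newcommand{\off}{U_{\rm off}}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title{Bifurcation and Global Attraction of Time-Periodic Surface Plasmons in the Three-Dimensional Maxwell--Bloch Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
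\maketitle

\begin{abstract}
We consider Maxwell's equations in $\R^3$ for a lossy Drude particle next to a pumped two-level medium. The system is causal, all harmonics are kept, no symmetry is assumed, and the field radiates into free space. For a small particle with a sharp simple resonance we determine the long time behaviour of all localized solutions, of any size. Up to a threshold value of the pump every solution dies out. Above it there is exactly one nontrivial time-periodic outgoing solution. This nonlinear surface plasmon attracts an open and dense set of initial data exponentially, and the remaining solutions die out. It bifurcates from a real eigenvalue of the linear problem, and we expand its amplitude and frequency. The assumptions on the particle hold for generic smooth shapes.
\end{abstract}

\section{Introduction}

We study the Maxwell--Bloch system
\begin{subequations}\label{MB}
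\begin{align}
&\pa_tE=c\,\nabla\times H-J-\pa_tP,\qquad \pa_tH=-c\,\nabla\times E, && x\in\R^3,\\
&\pa_tJ+2\kappa J=E, && x\in M,\label{Drude}\\
&\pa_tp=-(\gamma+\ri\Omega)p-\ri\gamma(d\cdot E)w,\qquad
\pa_tw=\gamma\Gamma(1-w)+\gamma(d\cdot E)\Imag p, && x\in G,\label{Bloch}
\end{align}
\end{subequations}
where $P=\kappa\mu\,d\Real p$. The bounded set $M$ is a metal particle and $J$ is its Drude current, with damping $\kappa>0$. The bounded set $G$ contains two-level atoms with dipole profile $d(x)\in\R^3$ and transition frequency $\Omega$. Their coherence $p\in\C$ and normalized inversion $w\in\R$ relax at the rates $\gamma$ and $\gamma\Gamma$, and $\mu\ge0$ measures the pump. The rest of space is vacuum. The units of time and length are the inverse plasma frequency and the size of the particle, so that the speed of light $c$ is large for a nanoparticle.

We ask whether the atoms can compensate the losses of a surface plasmon, so that a nonlinear oscillation with a real frequency results, and whether the dynamics selects this oscillation. We prove that both happen if $c^{-2}\ll\kappa\ll\gamma\ll1$ and $\Omega=\omega+\gamma\Delta$ is tuned to a simple plasmon frequency $\omega$. In terms of a normalized pump $r$ there is a threshold $r_*$ close to $1$. For $r>r_*$ generic solutions converge to a unique periodic orbit, whose frequency $\omega_r$ and electric field $E_r$ have the form
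$$\omega_r=\omega+\kappa\Delta+O(\eps\kappa),\qquad
E_r=\varrho_r\big(\cos(\omega_rt)E_0+O(\eps)\big),\qquad r\,g(\varrho_r^2)=1+O(\eps).$$
Here $\eps$ is the small parameter, $E_0$ is the electrostatic plasmon field, and $g$ is an explicit decreasing function. Neither the initial data nor $r-r_*$ need be small.

Dohnal and Romani \cite{DR} obtained nonlinear surface plasmons with real frequency by bifurcation from a simple eigenvalue of an operator pencil, and Dohnal and He \cite{DH} treated the transverse magnetic case. In these works the higher harmonics are dropped, gain and loss are balanced by $\mathcal{PT}$-symmetry, and the time evolution is not considered. In a causal medium this balance can hold only at isolated frequencies \cite{Zya}. Dohnal, Hanisch and He \cite{DHH} keep all harmonics in lossy media, but their solutions decay in time. Undamped polychromatic waves are known in problems with a variational structure, see Ohrem and Reichel \cite{OR}. In \eqref{MB} the balance is not imposed. It is produced by the saturation of the gain.

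The device described by \eqref{MB} is the spaser of Bergman and Stockman \cite{BS}, see also \cite{Sto}. At a formal level, the relations for $\omega_r$ and $\varrho_r$ belong to Lamb's semiclassical laser theory \cite{Lamb}. Komech \cite{Kom} names convergence to a time-periodic regime as the main problem in the theory of laser action. The rigorous results on such regimes that we know concern reduced models. These include a Hopf bifurcation for a mean field equation with one mode \cite{FM}, and periodic fields and single-frequency asymptotics for one driven mode \cite{Kom,KK}. Closest to our setting are the envelope equations of a ring cavity. They have attractors \cite{CFG,XM} and, when the field is slower than the atoms, a slow manifold constructed by Menon and Haller \cite{MH}. For the full three-dimensional equations, global solvability \cite{DoR} and conditions for convergence to stationary states \cite{Joch} are known. To our knowledge, even the existence of a self-sustained periodic solution has not been proved for the full equations in an open resonator.

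We borrow the adiabatic elimination of the atoms from laser theory, the use of the skew-symmetry in \eqref{Bloch} from \cite{CFG,DoR}, and the idea of a cone condition from \cite{FST,MH}. The decisive step here is a contraction estimate for the logarithm of the plasmon intensity as a function of the phase. It is uniform across the threshold.

Section \ref{S:main} contains the main result (Theorem \ref{T:main}) and its proof. Section \ref{S:real} identifies the bifurcation point with a real eigenvalue. In Section \ref{S:appl} we check the assumptions for generic particles and for ellipsoids.

\section{Bifurcation and attraction of time-periodic plasmons}\label{S:main}

\underline{Notation}: Functions on $M$ or $G$ are extended by zero. We write $\|\cdot\|_s$ for spatial $L^s$ norms and $\|\cdot\|$ for the norm of $L^2(M)$ and its powers. The ball of radius $R$ about $0$ is $\Bb_R$, and we fix $\Bb=\Bb_{R_0}\supset M\cup G$. For two solutions, $\delta X:=X_1-X_2$. Let $\Pi$ be the orthogonal projection of $L^2(\R^3)^3$ onto gradient fields; it is also bounded on $L^6$. The electrostatic plasmons are the eigenfunctions of the self-adjoint operator $T:=1_M\Pi1_M$ on $L^2(M)^3$.

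\medskip
We assume:
\begin{enumerate}[({A}1)]
\item $M$ is a bounded open set with Lipschitz boundary;
\item $\omega_0^2\in(0,1)$ is a simple isolated eigenvalue of $T$, with real eigenfunction $\varphi_0$, $\|\varphi_0\|=1$;
\item $G$ is bounded and measurable, ${\rm dist}(G,M)>0$, $d\in L^\infty(G,\R^3)$, and $\psi:=-d\cdot\Pi\varphi_0$ is nonzero in $L^2(G)$.
\end{enumerate}
Note that $\psi\in L^\infty(G)$. We put $\omega:=(\omega_0^2-\kappa^2)^{1/2}$, fix any $K\geq2$, and consider the parameters
\begin{equation}\label{par}
\Omega=\omega+\gamma\Delta,\quad \mu=\frac{4\omega(1+\Delta^2)}{\|\psi\|_2^2}\,r,\qquad
|\Delta|\le K,\quad K^{-1}\le\Gamma\le K,\quad 0\le r\le K.
\end{equation}
The small parameter and the saturation function are
$$\eps:=\gamma+\frac\kappa\gamma+\frac1{c^2\kappa},\qquad
g(\sigma):=\frac1{\|\psi\|_2^2}\int_G\psi^2w_0\,dx,\qquad
w_0:=\Big(1+\frac{\sigma\psi^2}{4\Gamma(1+\Delta^2)}\Big)^{-1}.$$
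Constants $C$, and those implied by $O(\cdot)$, depend only on $M,G,d,\omega_0,K$. We have $g(0)=1$, and $g$ and $-g'$ lie in $[C^{-1},C]$ on bounded subsets of $[0,\infty)$.

The phase space $\X$ consists of all $U=(E,H,J,p,w)\in L^2$ such that $b:=(p,w)\in L^\infty$, the distributions $\nabla\times E$ and $\nabla\times H$ have compact support, and
\begin{equation}\label{div}
\nabla\cdot H=0,\qquad \nabla\cdot(E+P+Q)=0\quad\text{for some }Q\in L^2(M)^3.
\end{equation}
Thus there are no external charges, and $Q$ is the polarization of the metal. A subset of $\X$ is \emph{bounded} if the $L^2$ norms, $\|b\|_\infty$ and the supports of the curls are uniformly bounded. A sequence \emph{converges} in $\X$ if it is bounded and converges in $L^2$. Open and dense sets are understood with respect to this convergence. The trivial state is $\off:=(0,0,0,0,1)$.

Let $j:=J+\pa_tP$ and $\Sigma(t):=(c|D|)^{-1}\sin(ct|D|)(1-\Pi)$, where $|D|$ is the Fourier multiplier $|\xi|$. A solution $U\in C(\R,L^2_{\rm loc})$ with bounded $b$ is \emph{outgoing} if its field is the retarded one. This means that, for some $Q$ with $\pa_tQ=J$,
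\begin{equation}\label{ret}
E=-\Pi(P+Q)-\pa_t\mathbf A,\qquad H=c\,\nabla\times\mathbf A,\qquad
\mathbf A(t)=\int_{-\infty}^t\Sigma(t-s)j(s)\,ds .
\end{equation}
On each ball the integral extends over a finite interval, see Lemma \ref{L:Huy}.

\begin{thm}\label{T:main}
Assume (A1)--(A3). There is $\eps_0>0$ such that for all $c,\kappa,\gamma>0$ with $\eps\le\eps_0$, and all $\Delta,\Gamma$ as in \eqref{par}, there is a threshold $r_*=1+O(\eps)$ with the following properties.
\begin{enumerate}[(i)]
\item Let $0\le r\le r_*$. Every solution of \eqref{MB} with data in $\X$ converges to $\off$ in $L^2_{\rm loc}$ as $t\to\infty$. There is no other time-periodic outgoing solution.
\item Let $r_*<r\le K$. Up to time shifts there is exactly one time-periodic outgoing solution $U_r\ne\off$. For every solution $U$ with data in $\X$, either
$$U(t)-U_r(t+s)\to0\ \text{ for some }s\in\R,\qquad\text{or}\qquad U(t)\to\off,$$
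exponentially in $L^2$ on each ball. The first alternative holds for an open and dense set of data, with locally uniform constants.
\item The frequency of $U_r$ is $\omega_r=\omega+\kappa\Delta+O(\eps\kappa)$. After a time shift its electric field satisfies
$$\sup_t\|E_r(t)+\varrho_r\cos(\omega_rt)\,\Pi\varphi_0\|_{L^2(\Bb)}\le C\eps\varrho_r,$$
where $r\,g(\varrho_r^2)=1+O(\eps)$ and $C^{-1}(r-r_*)\le\varrho_r^2\le C(r-r_*)$.
\end{enumerate}
\end{thm}

\begin{remark}
Smallness of $\eps$ means that the particle is small ($c^{-2}\ll\kappa$), that the plasmon is slower than the atoms ($\kappa\ll\gamma$), and that the gain line selects one plasmon ($\gamma\ll1$). We make no claim outside this regime. Some restriction is to be expected, since for comparable $\kappa$ and $\gamma$ the one-mode laser model is the Lorenz system \cite{Hak}. In contrast to \cite{DR}, the plasmon is bound to a particle rather than a flat interface, and the nonlinearity is that of the gain medium rather than a Kerr law.
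\end{remark}

\begin{remark}
The nonlinearity is not weak on the orbit: the weighted mean of the inversion drops from $1$ to about $1/r$. Moreover, all the infinitely many electrostatic plasmons have the same damping $\kappa$, so the losses do not single out $\varphi_0$.
\end{remark}

The proof has four steps. Huygens' principle turns \eqref{MB} into a system with a short delay. We then introduce the amplitude $\alpha$ of the resonant plasmon and subtract the response of the atoms to it. A cone argument shows that either the solution decays quickly, or $\alpha$ dominates all remainders. In the second case we divide by $|\alpha|$, use the phase of $\alpha$ as time, and show that the resulting system contracts. Throughout, $\eps$ is as small as needed. Note that $\kappa\le\eps\gamma\le\eps^2$ and $c^{-1}\le\eps^{3/2}$.

\subsection{Reduction to a delay system}

\textbf{The Cauchy problem.} Let $F:=d\cdot E$ and $\gamma_0:=\gamma\min\{1,\Gamma\}$. For given $E\in C(\R,L^2)$ and a.e.\ $x$, \eqref{Bloch} is an affine ODE in which $F$ multiplies a skew-symmetric matrix. Hence
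\begin{equation}\label{point}
\pa_t|b|\le-\gamma_0(|b|-K),\qquad \big|\pa_t|b|\big|\le C(1+|b|),\qquad
\big|\pa_t|\delta b|\big|\le C|\delta b|+\gamma|b_2||\delta F|.
\end{equation}
Since $\pa_tP=\kappa\mu d(\Omega\Imag p-\gamma\Real p)$, the map $E\mapsto\pa_tP$ is a Volterra operator which is Lipschitz in $L^2$ on bounded time intervals. Duhamel's formula and Banach's fixed point theorem give a unique solution $U\in C(\R,L^2)$. Condition \eqref{div} persists with $\pa_tQ=J$, and the supports of the curls spread with speed $c$. So the flow acts on $\X$ in both time directions, is continuous, and preserves boundedness.

\medskip\noindent\textbf{The radiation field.}
\begin{lemma}\label{L:Huy}
A solution of the vacuum Maxwell equations with divergence free $L^2$ data, whose curls are supported in $\overline{\Bb}_{R_1}$, vanishes on $\Bb_R$ for $ct\geq R+R_1$. For $v\in L^2(\Bb)^3$ we have $\Sigma(t)v=0$ on $\Bb_R$ for $ct\ge R+R_0$. Moreover,
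\begin{equation}\label{Sig}
\|\Sigma'\|_{L^2\to L^2}\le1,\qquad
\|\nabla\Sigma\|_{L^2\to L^2}+\|\Sigma\|_{L^2\to L^6}+\|\Sigma\|_{L^{6/5}\to L^2}\le C/c .
\end{equation}
\end{lemma}
\begin{proof}
The time derivative of the field solves the wave equation with data supported in $\overline{\Bb}_{R_1}$. By Huygens' principle the field is constant in time on $\Bb_R$ for $ct\ge R+R_1$. By the Riemann--Lebesgue lemma it tends weakly to zero there, so it vanishes. This applies to the field $(\Sigma'v,-c\nabla\times\Sigma v)$. Thus $\Sigma v$ is constant in time on $\Bb_R$, and it vanishes for the same reason. The bounds follow from Plancherel's theorem, Sobolev's inequality and duality.
\end{proof}

For data in $\X$, the pair $((1-\Pi)E,H)$ is the sum of such a vacuum field and $(-\pa_t,c\nabla\times)\int_0^t\Sigma(t-s)j(s)\,ds$. Hence \eqref{ret} holds on each ball after a finite time, uniformly for bounded sets of data. Put $\ell:=2R_0/c$ and $k:=\pa_tj$, and define $W$ on $\Bb$ by $E=-\Pi(P+Q)+\kappa W$. An integration by parts gives, for large $t$,
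\begin{equation}\label{W}
W(t)=-\frac1\kappa\int_{t-\ell}^t\Sigma(t-s)k(s)\,ds .
\end{equation}
For a large starting time $t_0$ we also write this as
\begin{equation}\label{W0}
W(t)=W^0(t)-\frac1\kappa\int_{t_0}^t\Sigma(t-s)k(s)\,ds\quad(t\ge t_0),\qquad W^0(t)=0\quad(t\ge t_0+\ell),
\end{equation}
with $W^0$ bounded in $L^6(\Bb)$. Since $\ell/(c\kappa)\le C\eps$, we get from \eqref{Sig}
\begin{equation}\label{West}
\|W(t)\|_6\le\|W^0(t)\|_6+C\eps\sup\{\|k(s)\|_2:\ \max(t_0,t-\ell)\le s\le t\}.
\end{equation}
Outgoing solutions satisfy \eqref{W} for all $t$, and the estimates below apply to them as well.

\medskip\noindent\textbf{The plasmon amplitude.} Let $\cQ:=\nabla H^1(M)$, and let $\pi$ and $\pi_0$ be the orthogonal projections onto $\cQ$ and $\varphi_0$. The operator $\Pi$ vanishes on $\cQ^\perp$. If $Q=\nabla v\in\cQ$, then by (A1) $v$ has, up to a constant, an extension with $\|\nabla v\|_{L^2(\R^3)}\le C\|Q\|$. Thus $\|Q\|^2=\langle\Pi Q,\nabla v\rangle\le C\|\Pi Q\|_2\|Q\|$, and $T\ge C^{-1}$ on $\cQ$. From now on we normalize $Q\in\cQ$, so that $Q$ depends continuously on $U$. We write $J=\pa_tQ+J_0$ with $J_0\in\cQ^\perp$.

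By (A3) the operator $Bu:=-1_M\Pi(du)$ is bounded from $L^1(G)$ to $\cQ$. Its adjoint $B^*Q=-d\cdot\Pi Q$ maps into $L^\infty(G)$, and $B^*\varphi_0=\psi$. Let $S:=(T-\kappa^2)^{1/2}$ on $\cQ$ and $Z:=Q+\ri S^{-1}(\pa_tQ+\kappa Q)$. Then \eqref{Drude} becomes
$$\pa_tZ=-(\kappa+\ri S)Z+\ri\kappa S^{-1}(\mu B\Real p+\pi W),\qquad
\pa_tJ_0=-2\kappa J_0+\kappa(1-\pi)W,$$
where $W$ is restricted to $M$. We remove the nonresonant part of the forcing by means of
$$L_+:=\tfrac12(S-\omega)^{-1}S^{-1}(1-\pi_0)B,\qquad L_-:=\tfrac12(S+\omega)^{-1}S^{-1}B .$$
By (A2) these operators are bounded on $L^1(G)$, uniformly in $\kappa$. Define $\alpha\in\C$ and $Y=(Y_1,J_0)$ by
$$Z-\kappa\mu(L_+p+L_-\bar p)=\alpha\varphi_0+Y_1,\qquad Y_1\perp\varphi_0 .$$
With $h:=Fw$ we have $q:=\pa_tp+(\kappa+\ri\omega)p=(\kappa-\gamma-\ri\gamma\Delta)p-\ri\gamma h$. Differentiation gives
\begin{equation}\label{red}
\dot\alpha=-(\kappa+\ri\omega)\alpha+\frac{\ri\kappa\mu}{2\omega}\int_G\psi p\,dx+\kappa\cE_1,\qquad
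\dot Y=\cA Y+\kappa\cE_2,\qquad F=\psi\Real\alpha+f .
\end{equation}
Here $\cA:={\rm diag}(-\kappa-\ri S,-2\kappa)$ is bounded, and $\Real\langle\cA Y,Y\rangle\le-\kappa\|Y\|^2$. The remainder $\cE=(\cE_1,\cE_2)$ consists of the two components of $\ri S^{-1}\pi W-\mu(L_+q+L_-\bar q)$, together with $(1-\pi)W$. Finally,
$$f:=B^*\Real\big(Y_1+\kappa\mu(L_+p+L_-\bar p)\big)-\kappa\mu\,d\cdot\Pi(d\Real p)+\kappa\,d\cdot W .$$

The quantities $\cE$, $f$ and $k=1_ME-2\kappa J+\pa_t^2P$ are real-linear functions of the current values of $(\alpha,Y,p,h,W)$. As such they obey
\begin{equation}\label{lin}
\begin{aligned}
\|\cE\|&\le C(\eps\|p\|_1+\eps\|h\|_1+\|W\|_2),\\
\|f\|_s&\le C(\|Y\|+\kappa\|p\|_s+\kappa\|W\|_s),&&s=2,6,\\
\|k\|_s&\le C(|\alpha|+\|Y\|+\|p\|_2+\|h\|_s+\|W\|_2),&&s=\tfrac65,2.
\end{aligned}
\end{equation}
These linear maps are affine in $r$, and their $r$-derivatives obey the same bounds.

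The variables $Q,J,P,j$ are bounded linear functions of $X:=(\alpha,Y,b)$. By \eqref{ret}, the field on a ball is a bounded linear function of $X$ on a finite time interval. It therefore suffices to prove all convergence statements for $X$, in the $L^2$ norm.

\subsection{The response of the atoms}

Let $\varrho:=|\alpha|$, $\sigma:=\varrho^2$ and $w_0=w_0(\sigma)$. We define $b^a(\alpha)=(p^a,w^a)$ by
$$p_0:=-\frac{\ri\psi w_0\alpha}{2(1+\ri\Delta)},\qquad
p^a:=p_0-\frac{\gamma\psi w_0}{4\omega}\bar\alpha,\qquad
w^a:=w_0+\frac{\gamma\psi}{4\omega}\Real(\alpha p_0).$$
If $\dot\alpha=-\ri\omega\alpha$ and $F=\psi\Real\alpha$, then
\begin{align*}
(\pa_t+\ri\omega)p^a&=-\tfrac{\ri\gamma}2\psi w_0\bar\alpha=-\gamma\big((1+\ri\Delta)p_0+\ri Fw_0\big),\\
\pa_tw^a&=\tfrac\gamma2\psi\Imag(\alpha p_0)=\gamma\big(\Gamma(1-w_0)+F\Imag p_0\big).
\end{align*}
So in this case $b^a$ solves \eqref{Bloch} up to $O(\gamma^2)$.

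For a true solution put $\beta=(\beta_p,\beta_w):=b-b^a(\alpha)$. By \eqref{par}, the first equation of \eqref{red} reads
\begin{equation}\label{alpha}
\dot\alpha=-\ri\omega\alpha+\kappa\Lambda,\qquad
\Lambda:=\big(r(1-\ri\Delta)g(\sigma)-1\big)\alpha+\cR,
\end{equation}
where $\cR:=\cE_1+\frac{\ri\mu}{2\omega}\int_G\psi(\beta_p+p^a-p_0)\,dx$. Furthermore,
\begin{equation}\label{beta}
\begin{aligned}
\pa_t\beta_p&=-(\gamma+\ri\Omega)\beta_p-\ri\gamma F\beta_w-\ri\gamma fw^a+\gamma\eps R_p,\\
\pa_t\beta_w&=-\gamma\Gamma\beta_w+\gamma F\Imag\beta_p+\gamma f\Imag p^a+\gamma\eps R_w.
\end{aligned}
\end{equation}
The term $\gamma\eps R$ is the sum of the above $O(\gamma^2)$ residual and $-\kappa Db^a(\alpha)[\Lambda]$. Since $\gamma^2+\kappa\le\gamma\eps$, it defines a smooth $L^\infty(G)$-valued function $R(\alpha,\Lambda)$, whose $C^1$ norm on bounded sets is at most $C$.

Observe that $p^a$ is linear and $w^a-1$ is quadratic in $(\alpha,\bar\alpha)$, with coefficients smooth in $\sigma$. Hence, if $\alpha=\varrho e^{-\ri\theta}$ and $\Lambda=\lambda\alpha$, then
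\begin{equation}\label{smooth}
w^a,\quad \frac{p^a}\varrho,\quad \frac{p^a-p_0}{\gamma\varrho},\quad \frac{R_p}\varrho,\quad \frac{R_w}\sigma
\qquad\text{are smooth in $(\sigma,\theta,\lambda)$ up to $\sigma=0$,}
\end{equation}
with values in $L^\infty(G)$ and again with uniform $C^1$ bounds.

\subsection{Cone argument}

For $0<\nu<\kappa$ and $y\geq0$ let $y^*(t):=\sup_{t_0\le s\le t}e^{\nu(s-t_0)}y(s)$. We use repeatedly that
\begin{equation}\label{Gron}
\dot y\le-\nu'y+G_0\ \text{ with }\nu'>\nu\quad\Longrightarrow\quad y^*\le y(t_0)+G_0^*/(\nu'-\nu).
\end{equation}

\begin{lemma}\label{L:abs}
There is $C_0$ such that, if \eqref{W0} holds and $\|b(t_0)\|_\infty\le K+2$, then
$$|\alpha|+\|Y\|+\|W\|_6\le C_0\big(1+Ne^{-\kappa(t-t_0)/2}\big)\qquad\text{for }t\ge t_0,$$
where $N:=|\alpha(t_0)|+\|Y(t_0)\|+\sup\|W^0\|_6$.
\end{lemma}
\begin{proof}
By \eqref{point}, $\|b\|_\infty\le K+2$ for $t\ge t_0$. Let $y=|\alpha|+\|Y\|$ and $v=\|W\|_6$. By \eqref{lin}, $\|h\|_2+\|k\|_2\le C(1+y+v)$, and so $\dot y\le-\kappa y+C\kappa(1+\eps y+v)$. Take $\nu=\kappa/2$. Then \eqref{Gron} and \eqref{West} give
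$$y^*\le N+C(1^*+\eps y^*+v^*),\qquad v^*\le2N+C\eps(1^*+y^*+v^*),$$
where $1^*=e^{\nu(t-t_0)}$. For small $\eps$ this proves the claim.
\end{proof}

We call a solution \emph{settled from $t_0$} if \eqref{W0} holds and, for $t\ge t_0$, we have $\|b\|_\infty\le K+2$ and $|\alpha|+\|Y\|+\|W\|_6\le2C_0$. Then $\|F\|_6+\|k\|_2+\|\beta\|_\infty+|\Lambda|\le C$. By \eqref{point} and Lemma \ref{L:abs}, every solution is settled from some $t_0$, which is uniform for bounded sets of data. Increasing $t_0$ by $\ell$, we may also assume $\sup\|W^0\|_6\le C$. We now fix
$$\eta:=g(4C_0^2)/6,\qquad \nu:=(1-\eta)\kappa\ \text{ if }r\ge\tfrac12,\qquad \nu:=\kappa/4\ \text{ if }r<\tfrac12.$$
For $r\geq\frac12$, settled solutions satisfy $rg(\sigma)\ge3\eta$.

\begin{lemma}\label{L:cone}
Let $U_1,U_2$ be settled from $t_0$, with the same $r$, and let $|\alpha_2|+\|\beta_2\|_6+\|f_2\|_6\le\eps$ for $t\ge t_0$. Put $a:=|\delta\alpha|$, $\tilde a:=e^{\nu(t-t_0)}a$ and
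$$D:=\|\delta Y\|+\|\delta\beta\|_6+\|\delta W\|_6,\qquad
I:=\|\delta Y(t_0)\|+\|\delta\beta(t_0)\|_6+\sup\|\delta W^0\|_6 .$$
\begin{enumerate}[(a)]
\item We have $D^*\le C(I+\eps a^*)$.
\item If $r<\frac12$, then $\tilde a$ is bounded.
\item Let $r\ge\frac12$, and suppose that $\tilde a(t_1)=a^*(t_1)>0$ and $\eps\tilde a(t_1)\ge I$ for some $t_1\geq t_0$. Then $D\le C\eps a$ and $\frac{d}{dt}\tilde a\ge\eta\kappa\tilde a$ for all $t\ge t_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $D=y+z+v$ for the three terms, and let $A=a+D$. From \eqref{lin} and $\|\delta h\|_2\le\|\delta F\|_2\|w_2\|_\infty+\|F_1\|_3\|\delta w\|_6$ we obtain
$$\|\delta f\|_6\le C(y+\eps A),\quad \|\delta k\|_2+|\delta\Lambda|\le CA,\quad
\|\delta\cE\|\le C(v+\eps A),\quad|\delta\cR|\le C(D+\eps A).$$
In the difference of the equations \eqref{beta}, the terms containing $F_1\delta\beta$ are skew-symmetric. Thus, pointwise in $x$,
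$$\pa_t|\delta\beta|\le-\gamma_0|\delta\beta|+C\gamma\big((a+|\delta f|)|\beta_2|+|\delta f|+a|f_2|+\eps A\big).$$
We use $\|\beta_2\|_\infty\le C$ and $\|\beta_2\|_6+\|f_2\|_6\le\eps$ to get
$$\dot z\le-\gamma_0z+C\gamma(y+\eps A),\qquad \dot y\le-\kappa y+C\kappa(v+\eps A).$$
Also $v^*\le2I+C\eps A^*$ by \eqref{West}. Now \eqref{Gron} yields $D^*\le C(I+\eps A^*)$, which gives (a).

Since $|\alpha_2|\le\eps$, equation \eqref{alpha} implies
$$|\dot a-\kappa(rg(\sigma_1)-1)a|\le C\kappa(\eps a+D)\qquad\text{wherever }a>0.$$
At a time when $\tilde a=a^*>0$ and $\eps\tilde a\ge I$, part (a) gives $D\le C\eps a$, and therefore
$$\tfrac d{dt}\log\tilde a=\nu+\kappa\big(rg(\sigma_1)-1+O(\eps)\big).$$
For $r<\frac12$ this is negative, so $\tilde a$ never exceeds $\max\{\tilde a(t_0),I/\eps\}$. For $r\ge\frac12$ it is at least $\eta\kappa$, so the two conditions persist for all later times.
\end{proof}

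Apply the lemma with $U_2=\off$, for which $I\le C$. If $e^{\nu t}\varrho$ is bounded, we call the solution \emph{quenched}. By (a) it then tends to $\off$ exponentially. Otherwise we call it \emph{active}. In that case $r\ge\frac12$, and the hypothesis of (c) is met. It is met no later than any time $t_2$ with
\begin{equation}\label{crit}
e^{\nu(t_2-t_0)}\varrho(t_2)>C_1/\eps,
\end{equation}
where $C_1$ is a fixed constant exceeding $I$ and $\varrho(t_0)$.

\begin{lemma}\label{L:dense}
For $r\ge\frac12$, the data of active solutions are dense in $\X$.
\end{lemma}
\begin{proof}
Let $U_2$ be quenched. Choose $t_0$ so large that $U_2$ satisfies the hypotheses of Lemma \ref{L:cone}, with $\|b_2(t_0)\|_\infty\le K+1$ and with $N\le\frac12$ in Lemma \ref{L:abs}. For small $s>0$ define $U_1(t_0)$ by $\alpha_1=\alpha_2+s$, leaving $Y$, $\beta$, $(1-\Pi)E$ and $H$ unchanged. This determines $b,Z,Q,J$ and $\Pi E=-\Pi(P+Q)$, and hence an element of $\X$.

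At $t_0$ we have $\delta Z=s\varphi_0+O(\kappa s)$. As $s$ is real and $\pa_tQ=S\Imag Z-\kappa\Real Z$, it follows that $\|\delta j(t_0)\|_2\le C\kappa s$. By Duhamel's formula $U_1$ satisfies \eqref{W0} with
$$\delta W^0(t)=-\kappa^{-1}\Sigma(t-t_0)\,\delta j(t_0).$$
Thus $I\le Cs/c\le\eps s$. By Lemma \ref{L:abs}, $U_1$ is settled from $t_0$, and Lemma \ref{L:cone}(c) applies with $t_1=t_0$. So $e^{\nu t}|\delta\alpha|$ is unbounded, and $U_1$ is active. Solving backwards from the fixed time $t_0$, we get $U_1(0)\to U_2(0)$ in $\X$ as $s\to0$.
\end{proof}

\subsection{Contraction argument}

Let $U$ be active and write $\alpha=\varrho e^{-\ri\theta}$. A hat denotes division by $\varrho$. We put $\xi:=\beta_p/\varrho$, $\zeta:=\beta_w/\sigma$ and $\lambda:=\Lambda/\alpha$. Then $\hat F=\psi\cos\theta+\hat f$, and
\begin{subequations}\label{polar}
\begin{align}
\dot\sigma&=2\kappa\sigma\Real\lambda,\qquad \dot\theta=\omega-\kappa\Imag\lambda,\qquad
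\lambda=r(1-\ri\Delta)g(\sigma)-1+e^{\ri\theta}\hat\cR,\label{p:sig}\\
\pa_t\hat Y&=(\cA-\kappa\Real\lambda)\hat Y+\kappa\hat\cE_2,\label{p:Y}\\
\pa_t\xi&=-(\gamma+\ri\Omega+\kappa\Real\lambda)\xi-\ri\gamma\sigma\hat F\zeta-\ri\gamma\hat fw^a+\gamma\eps R_p/\varrho,\label{p:xi}\\
\pa_t\zeta&=-(\gamma\Gamma+2\kappa\Real\lambda)\zeta+\gamma\hat F\Imag\xi+\gamma\hat f\Imag\hat p^a+\gamma\eps R_w/\sigma.\label{p:ze}
\end{align}
\end{subequations}
For all large $t$ we have
\begin{equation}\label{act}
\|\hat Y\|+\|\xi\|_6+\|\hat W\|_6+\|\hat f\|_6+|\hat\cR|+\|\zeta\|_3\le C\eps,\qquad
\|\hat F\|_6+\|\hat p\|_6+\|\hat k\|_2+|\lambda|\le C.
\end{equation}
Except for the bound on $\zeta$, this follows for $t\ge t_2$ from Lemma \ref{L:cone}(c) and \eqref{lin}. Equation \eqref{p:ze} then gives $\frac d{dt}\|\zeta\|_3\le-\frac12\gamma_0\|\zeta\|_3+C\gamma\eps$. So the bound on $\zeta$ holds after a waiting time controlled by a lower bound for $\varrho(t_2)$.

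Since $\dot\theta=\omega+O(\kappa)$, we may take $\theta$ as the independent variable; a prime denotes $d/d\theta$. The system is $2\pi$-periodic in $\theta$, and \eqref{polar}, \eqref{act} give
\begin{equation}\label{Lip}
|(\log\sigma)'|\le C\kappa,\qquad\|\hat Y'\|\le C\eps,\qquad\|\xi'\|_2+\|\zeta'\|_2\le C.
\end{equation}
We now compare two active solutions \emph{at equal phase} $\theta$, allowing different pumps $r_1,r_2\in[\frac12,K]$. Let
\begin{gather*}
u:=\log\frac{\sigma_1}{\sigma_2},\qquad y:=\|\delta\hat Y\|,\qquad v:=\|\delta\hat W\|_2,\qquad
z^2:=\|\delta\xi\|_2^2+\min\{\sigma_1,\sigma_2\}\|\delta\zeta\|_2^2,\\
D:=y+z+v,\qquad A:=|\delta\sigma|+|\delta r|+D .
\end{gather*}
The weight in $z$ preserves the skew-symmetry of the Bloch equations at all amplitudes. Note that $A\le C$.

\begin{prop}\label{P:contr}
Let both solutions satisfy \eqref{W} and \eqref{act} for $\theta\ge\theta_0-1$, and put $I:=A(\theta_0)+\int_{\theta_0-1}^{\theta_0}A$. Then $|\delta\lambda|\le CA$ and, for all $\theta_1\ge\theta_0$,
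\begin{gather}
\int_{\theta_0}^{\theta_1}\Big|u'-\frac{2\kappa}\omega\,\delta\big(rg(\sigma)\big)\Big|\le CI+C\eps\kappa\int_{\theta_0}^{\theta_1}A,\label{key1}\\
|u(\theta_1)|+C^{-1}\kappa\int_{\theta_0}^{\theta_1}A\le|u(\theta_0)|+CI+C\kappa|\delta r|(\theta_1-\theta_0).\label{key2}
\end{gather}
\end{prop}
\begin{proof}
For the estimates at a given $\theta$ we may label the solutions so that $\sigma_1\le\sigma_2$. Since the phases agree, $\delta\hat F=\delta\hat f$.

\emph{Remainders.} By \eqref{smooth} and $\delta w=\delta w^a+\sigma_1\delta\zeta+\delta\sigma\,\zeta_2$, we have $\|\delta\hat p\|_2+\|\delta w\|_2\le CA$. Moreover,
$$\|\delta\hat h\|_{6/5}\le C\|\delta\hat f\|_2+\|\hat F_2\|_3\|\delta w\|_2 .$$
From \eqref{lin}, including the $r$-derivatives, and from \eqref{act} we infer
\begin{equation}\label{rem}
\begin{gathered}
\|\delta\hat f\|_2\le C(y+\eps A),\qquad\|\delta\hat\cE\|\le C(v+\eps A),\qquad\|\delta\hat k\|_{6/5}\le CA,\\
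|\delta\hat\cR|\le C(D+\eps A),\qquad|\delta\lambda|\le CA,\qquad|\delta\dot\theta|\le C\kappa A .
\end{gathered}
\end{equation}
The change of variable enters through the identity $\dot\theta_1(\delta V)'=\delta(\pa_tV)-\delta\dot\theta\,V_2'$, valid for any quantity $V$.

\emph{Estimate of $y$.} We have $\Real\lambda_1\ge2\eta-1$, so $\cA-\kappa\Real\lambda_1$ is dissipative with rate $2\eta\kappa$. The terms $\kappa\,\delta(\Real\lambda)\hat Y_2$ and $\delta\dot\theta\,\hat Y_2'$ are $O(\kappa\eps A)$. Hence \eqref{p:Y} gives
\begin{equation}\label{y}
y'\le-C^{-1}\kappa y+C\kappa(v+\eps A).
\end{equation}

\emph{Estimate of $z$.} In \eqref{p:xi} and \eqref{p:ze} we split
$$\delta(\sigma\hat F\zeta)=\sigma_1\hat F_1\delta\zeta+\sigma_1\zeta_2\,\delta\hat f+\delta\sigma\,\hat F_2\zeta_2,\qquad
\delta(\hat F\Imag\xi)=\hat F_1\Imag\delta\xi+\delta\hat f\Imag\xi_2 .$$
The first terms on the two right hand sides cancel in $(z^2)'$. For the others we use
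$$|\sigma_1\zeta_2|+|\sqrt{\sigma_1}\,\xi_2|\le2|\beta_2|\le C,\qquad
\|\hat F_2\zeta_2\|_2\le\|\hat F_2\|_6\|\zeta_2\|_3\le C\eps .$$
By \eqref{smooth} and $\|\hat f_2\|_2\le C\eps$, the differences of the last two terms in \eqref{p:xi} and \eqref{p:ze} are bounded in $L^2$ by $C\gamma(\|\delta\hat f\|_2+\eps A)$. The terms containing $\kappa\,\delta\lambda$ or $\delta\dot\theta$ are $O(\kappa A)=O(\gamma\eps A)$, by \eqref{Lip}. The terms with $\kappa\Real\lambda_1$ and the derivative of the weight contribute $O(\kappa z^2)$, which the damping absorbs. Therefore, almost everywhere,
\begin{equation}\label{z}
z'\le-C^{-1}\gamma z+C\gamma(y+\eps A).
\end{equation}

\emph{Estimate of $v$.} As $\dot\theta\le2$, formula \eqref{W} becomes
$$\hat W(\theta)=-\frac1\kappa\int_{\theta-2\ell}^\theta\Sigma\big(t(\theta)-t(\vartheta)\big)\,
\frac{\varrho(\vartheta)}{\varrho(\theta)}\,\frac{\hat k(\vartheta)}{\dot\theta(\vartheta)}\,d\vartheta .$$
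By \eqref{p:sig} and \eqref{rem}, the values of $t(\theta)-t(\vartheta)$ and of $\varrho(\vartheta)/\varrho(\theta)$ for the two solutions differ by at most $C\kappa\int_{\theta-2\ell}^\theta A$. We use the bound on $\Sigma'$ in \eqref{Sig} for the difference of the kernels, and the $L^{6/5}\to L^2$ bound for the other terms. This gives $v(\theta)\le C(c\kappa)^{-1}\int_{\theta-2\ell}^\theta A$, and so
\begin{equation}\label{v}
\int_{\theta_0}^{\theta_1}v\le C\eps\int_{\theta_0-1}^{\theta_1}A .
\end{equation}

\emph{Conclusion.} Integrating \eqref{y} and \eqref{z} and inserting \eqref{v}, we find
\begin{equation}\label{D}
\int_{\theta_0}^{\theta_1}D\le C\kappa^{-1}I+C\eps\int_{\theta_0}^{\theta_1}A .
\end{equation}
Since $(\log\sigma)'=2\kappa\Real\lambda/\dot\theta$, \eqref{rem} gives $|u'-\frac{2\kappa}\omega\delta(rg(\sigma))|\le C\kappa(D+\eps A)$. With \eqref{D} this proves \eqref{key1}. Finally, $u$ has the sign of $\delta\sigma$, while $g'\le-C^{-1}$ and $|\delta\sigma|=A-D-|\delta r|$. Hence
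$$|u|'\le-C^{-1}\kappa A+C\kappa(|\delta r|+D+\eps A).$$
Integration and \eqref{D} yield \eqref{key2}.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

For $r<\frac12$ every solution is quenched, which gives (i) in this range. Let $r\ge\frac12$. Active solutions exist by Lemma \ref{L:dense}.

\medskip\noindent\textbf{Solutions with the same pump.} For two active solutions with $r_1=r_2$, \eqref{key2} shows that $u$ is bounded and that $\int^\infty A<\infty$. In particular we may compare a solution with its own shift by $2\pi$ in $\theta$. It follows that $\sigma(\cdot+2\pi n)$ converges in $L^1(0,2\pi)$. Hence the mean saturation
$$m(r):=\lim_{n\to\infty}\frac1{2\pi}\int_{2\pi n}^{2\pi(n+1)}\big(1-g(\sigma)\big)\,d\theta$$
exists and is the same for all active solutions. By \eqref{Lip}, $\sigma$ is comparable to its mean over each period. If $m(r)=0$, then $\sigma\to0$, and by \eqref{act} all solutions tend to $\off$. If $m(r)>0$, then $\liminf\sigma>0$.

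Suppose that $m(r)>0$ and $\sigma_1,\sigma_2\ge\sigma_0>0$. Then $|u|\le A/\sigma_0$. For $\mathcal N(\theta):=\int_\theta^\infty A$, \eqref{key2} gives
$$\mathcal N(\theta)\le C_*\Big(A(\theta)+\int_{\theta-1}^\theta A\Big),$$
where $C_*$ depends only on $\kappa$, $\sigma_0$ and the constants $C$. Averaging over $[\theta-1,\theta]$, we get $\mathcal N(\theta)\le2C_*(\mathcal N(\theta-2)-\mathcal N(\theta))$. So $\mathcal N$ decays exponentially. By \eqref{Lip}, so do $\delta\sigma$, $\delta\hat Y$, $\delta\xi$ and $\delta\zeta$, pointwise in $\theta$. Since $|\delta\dot\theta|\le C\kappa A$, the difference $t_1(\theta)-t_2(\theta)$ tends exponentially to some $s\in\R$. As $X$ is Lipschitz in $t$ with values in $L^2$, we conclude that
\begin{equation}\label{sync}
X_1(t+s)-X_2(t)\to0\quad\text{exponentially.}
\end{equation}

\noindent\textbf{The periodic solution.} Let $m(r)>0$. Applied to an active solution and its shift by $2\pi$, \eqref{sync} says that $X(t+\tau)-X(t)\to0$ exponentially, where $\tau=\lim(t(\theta+2\pi)-t(\theta))>0$. Hence $X(\cdot+n\tau)$ converges locally uniformly to a $\tau$-periodic function. By \eqref{ret}, $U(\cdot+n\tau)$ converges in $L^2_{\rm loc}$ to a $\tau$-periodic outgoing solution $U_r$; the products in \eqref{Bloch} converge in $L^1$. This solution is active, and its phase increases by $2\pi$ in time $\tau$. By \eqref{sync}, every active solution converges exponentially to a shift of $U_r$.

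Any periodic outgoing solution other than $\off$ is active and has $\liminf\sigma>0$. So it exists only if $m(r)>0$. It is then asymptotic to a shift of $U_r$, and by periodicity equal to that shift.

\medskip\noindent\textbf{The threshold.} Let $r_1<r_2$ and $m_i=m(r_i)$. By \eqref{key2} the long time mean of $A$ is at most $C(r_2-r_1)$. Thus $m$ is Lipschitz with constant $C$. If $m_1>0$, then $u$ is bounded below. Dividing \eqref{key1} by $\theta_1\to\infty$, we get
$$0\le r_1(1-m_1)-r_2(1-m_2)+C\eps(r_2-r_1).$$
Since $1-m_2\ge6\eta$, this implies
\begin{equation}\label{mono}
m_2-m_1\ge C^{-1}(r_2-r_1).
\end{equation}
Next, $\Real\lambda=rg(\sigma)-1+O(\eps)$. If $m(r)>0$, then $\Real\lambda$ vanishes somewhere on $U_r$, so $r\ge1-C\eps$. If $m(r)=0$, then $\sigma\to0$ and $\Real\lambda\le0$ at arbitrarily late times, so $r\le1+C\eps$. Consequently $\{m>0\}=(r_*,K]$ for some $r_*=1+O(\eps)$. By \eqref{mono} and the Lipschitz bound,
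\begin{equation}\label{mr}
C^{-1}(r-r_*)\le m(r)\le C(r-r_*)\qquad\text{for }r>r_*.
\end{equation}
This proves (i), as well as the uniqueness and the alternative in (ii).

\medskip\noindent\textbf{The basin of attraction.} Let $r>r_*$. The data of active solutions are dense by Lemma \ref{L:dense}. Let $U$ be active and $U^n(0)\to U(0)$ in $\X$. All these solutions are settled from a common time $t_0$. The strict inequality \eqref{crit} holds for $U$ at some $t_2$, and hence for $U^n$ when $n$ is large. So these $U^n$ are active, with a common lower bound for $\varrho(t_2)$, and they satisfy \eqref{act} from a common time on. Comparing them with $U_r$ in \eqref{key2} gives a common lower bound $\sigma_0$. The constants in \eqref{sync} are therefore uniform. This completes (ii).

\medskip\noindent\textbf{The expansion.} Let $\varrho_r$ be the maximum of $\varrho$ on $U_r$. At the maximum $\Real\lambda=0$, so $rg(\varrho_r^2)=1+O(\eps)$. By \eqref{Lip}, $\varrho=\varrho_r(1+O(\kappa))$. Hence $m(r)$ is comparable to $\varrho_r^2$, and \eqref{mr} gives the bounds on $\varrho_r$. Further, $\lambda=-\ri\Delta+O(\eps)$, so that $\dot\theta=\omega+\kappa\Delta+O(\eps\kappa)$. This is the expansion of $\omega_r=2\pi/\tau$. After a time shift, $\theta=\omega_rt+O(\eps\kappa)$. Finally, by \eqref{act},
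$$E=-\Pi(P+Q)+\kappa W=-(\Real\alpha)\,\Pi\varphi_0+O(\eps\varrho)\quad\text{in }L^2(\Bb).$$
This proves (iii). \qed

\section{Bifurcation from a real eigenvalue}\label{S:real}

The threshold was found above without solving a spectral problem. We now show that it is a bifurcation point of the kind studied in \cite{DR}. The linearization of \eqref{MB} at $\off$ is obtained by freezing $w=1$.

\begin{prop}
In the setting of Theorem \ref{T:main}, the limit $\omega_*:=\lim_{r\downarrow r_*}\omega_r$ exists, and $|\omega_r-\omega_*|\le C\kappa(r-r_*)$. At $r=r_*$ the linearized system has a nonzero outgoing solution which is time-harmonic with the real frequency $\omega_*$.
\end{prop}
\begin{proof}
For two periodic solutions $U_{r_1},U_{r_2}$ the function $A$ is $2\pi$-periodic. So \eqref{key2} gives $\int_0^{2\pi}A\le C|r_1-r_2|$. Since $\tau=\int_0^{2\pi}\dot\theta^{-1}d\theta$ and $|\delta\dot\theta|\le C\kappa A$, the claim about $\omega_r$ follows.

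As $r\downarrow r_*$, we have $\sigma\to0$, and $\lambda$, $\hat Y$, $\xi$ converge in $L^1$ with respect to $\theta\in(0,2\pi)$. By \eqref{Lip} the convergence of $\hat Y$ and $\xi$ is uniform. Normalize $\theta=0$ at $t=0$. By \eqref{p:sig}, $(\alpha,Y,p)/\varrho_r$ converges locally uniformly in $t$. By \eqref{ret} the fields divided by $\varrho_r$ converge in $L^2_{\rm loc}$, while $w\to1$ in $L^2$. The limit is an outgoing solution of the linearized system with period $2\pi/\omega_*$. Its first temporal harmonic is again such a solution, and it is nonzero by Theorem \ref{T:main}(iii).
\end{proof}

\section{Applications to metal nanoparticles}\label{S:appl}

It remains to exhibit structures satisfying (A1)--(A3). Let $M$ be a smooth bounded domain with connected exterior.

\paragraph{Verification of (A2): generic shapes.} The space $\cQ$ is the orthogonal sum of $\nabla H_0^1(M)$, on which $T=1$, and the harmonic gradients. On the latter, $\Pi Q$ is the gradient of a single layer potential with density $n\cdot Q$. The jump relation gives $n\cdot TQ=(\frac12-\mathcal K^*)(n\cdot Q)$, where $\mathcal K^*$ is the compact Neumann--Poincar\'e operator, cf.\ \cite{FP}. So every simple eigenvalue $\lambda\in(-\frac12,\frac12)\setminus\{0\}$ of $\mathcal K^*$ yields (A2) with $\omega_0^2=\frac12-\lambda$. For a Baire generic smooth boundary all nonzero eigenvalues of $\mathcal K^*$ are simple \cite[Theorem 1.1]{AKMP}.

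\paragraph{Verification of (A2): ellipsoids.} For the unit ball the eigenvalues of $T$ in $(0,1)$ are $l/(2l+1)$, $l\ge1$, with multiplicity $2l+1$. In particular $\frac13$ is isolated and triple. Let $M=\mathsf D\Bb_1$ with $\mathsf D={\rm diag}(a_1,a_2,a_3)$. The substitution $x\mapsto\mathsf Dx$ transfers $T$ to the unit ball and replaces the symbol of $\Pi$ by the projection onto $\mathsf D^{-1}\xi$. The resulting operator is norm continuous in $\mathsf D$. So for $\mathsf D$ near the identity, the spectrum near $\frac13$ has total multiplicity three.

The constant fields along the axes are eigenfunctions of $T$. Their eigenvalues are the classical depolarization factors
$$\frac{a_1a_2a_3}2\int_0^\infty\frac{ds}{(s+a_i^2)\prod_{l=1}^3(s+a_l^2)^{1/2}},\qquad i=1,2,3.$$
They tend to $\frac13$ as $\mathsf D$ tends to the identity, and they are distinct if the $a_i$ are. Thus all three dipole plasmons of a nearly spherical ellipsoid with distinct axes satisfy (A2).

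\paragraph{Verification of (A3).} We have $\|1_M\Pi\varphi_0\|^2=\omega_0^4<\omega_0^2=\|\Pi\varphi_0\|_2^2$. Hence $\Pi\varphi_0$ is a nonzero real-analytic field outside $\overline M$. For a suitable constant vector $d$, the function $d\cdot\Pi\varphi_0$ vanishes there only on a null set. Then (A3) holds for every bounded $G$ of positive measure at a positive distance from $M$, for instance a shell of gain material around the particle.

\paragraph{Radiation.} By the proof of Theorem \ref{T:main}(iii), the current of $U_r$ is $j=-\omega\varrho_r\sin(\omega_rt)\varphi_0+O(\eps\varrho_r)$ in $L^2$. The far field of its first harmonic in the direction $n$ is therefore a nonzero multiple of $n\times\int_M\varphi_0\,dx+O(\eps)$. For the dipole plasmons of an ellipsoid this does not vanish identically. The limiting state then emits light of frequency $\omega_r$ for all time and has infinite total energy, so the convergence in Theorem \ref{T:main}(ii) can only be local in space.

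\end{document}
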